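\documentclass[aps,pra,onecolumn,notitlepage,floatfix]{revtex4-2}
\usepackage{amssymb,amsmath,amsfonts}

\def\<{\langle}
\def\>{\rangle}
\def\set#1{{\sf #1}}
\def\map#1{{\mathcal{#1}}}
\def\Tr{\operatorname{Tr}}
\def\Qs{Q_{\rm ss}}
\def\op{{\rm op}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\def\Proof{\medskip\par\noindent{\bf Proof. }}
\def\Done{$~\Box$\par\medskip}

\begin{document}
\title{Asymptotic properties of quantum capacities at the no-cloning point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The capacities of noisy quantum channels are studied close to the noise level at which the no-cloning theorem forces them to vanish. It is shown that the quantum and private capacities of the qubit depolarizing channel with error probability $p$ are at most $\exp[-(2.59+o(1))/\sqrt{1-4p}\,]$. Thus they vanish faster than any power of $1-4p$, whereas earlier upper bounds vanish linearly. Analogous bounds are derived for the BB84 channel and for the quantum capacity of noisy bosonic Gaussian channels. They remain valid if symmetric side channels are free. For this assisted capacity a construction of input states is presented which determines the constant in the exponent exactly for the BB84 channel and to within $0.3\%$ for the depolarizing channel. As a consequence, degradable extensions cannot determine any of these capacities of the depolarizing channel.
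\end{abstract}

\maketitle

\section{Introduction}
The quantum capacity $Q$ and the private capacity $P$ of a channel are the largest rates at which it can carry quantum states and secret messages. They set the limits of quantum error correction and of key distribution with one-way postprocessing. Because of superadditivity \cite{DSS} both are hard to evaluate even for qubit channels, especially at high noise.

The basic restriction in this regime comes from the no-cloning theorem. Both capacities vanish as soon as the channel is antidegradable, i.e. as soon as the environment can simulate the receiver. We call the noise level at which this sets in the no-cloning point. For the depolarizing channel it is $p=1/4$, and the associated bound is $Q\leq 1-4p$ bits \cite{Bruss,Cerf}. Recent codes have narrowed the gap between tolerable noise levels and the no-cloning point, both for qubits \cite{Agarwal,Ahmed} and for bosonic modes \cite{Mele}.

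This raises the question of how fast a capacity can grow when the noise drops below the no-cloning point, and in particular whether the linear order of the no-cloning bound is correct. The same question has been open for the capacity $\Qs\geq Q$ with symmetric side channels of Smith, Smolin and Winter \cite{SSW}. This capacity is additive, but its formula involves an auxiliary system of unbounded dimension, which has prevented even a numerical evaluation.

Many improvements of the no-cloning bound are known. Most of them rest on the degradable extensions of Smith and Smolin \cite{SS} or on approximate versions of them \cite{LDS,Fanizza,Kianvash}, including the optimized extensions of Zhu, Mao, Fang and Wang \cite{ZMFW}. Similar methods apply to Gaussian channels \cite{Rosati,Lin}. To our knowledge all these bounds for the depolarizing channel vanish linearly at $p=1/4$, and no earlier bound for the channels treated here vanishes faster than a power.

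It is the purpose of this paper to answer these questions. If $\delta$ denotes the distance from the no-cloning point, we prove for the depolarizing and BB84 channels that
\begin{equation}
Q\leq P\leq 2\Qs=\exp[-\Theta(1/\sqrt\delta)].
\end{equation}
So the assisted capacity has an essential singularity, and no power law describes any of the three capacities. Our lower bounds concern $\Qs$ only. We do not determine the noise level at which the unassisted capacities become zero.

Our argument is related to an idea which Novotn\'y, Alber and Jex used for quantum Markov chains \cite{NAJ}. The operator Schwarz inequality turns a quantum operation into a Hilbert space contraction in two ways, one for each operator ordering, and the operators which survive the noise saturate it. We apply the inequality to the decoder of a code. A good code nearly saturates the inequality in one ordering, while in the other ordering the inequality gives an exponentially small bound. We connect the two orderings by a rational function whose degree is proportional to the block length. Potential theory then limits the rate.

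Some ingredients have close relatives in earlier work. Zhu and Wang \cite{ZW} proved that certain capacities vanish by means of non-positive maps obeying a Schwarz inequality, and Hirche \cite{Hirche} related such maps to channel orders and erasure assistance. Kondra et al. \cite{Kondra} and Beigi and Tomamichel \cite{BT} used polynomial approximation to prove strong converses, in the former case together with a no-cloning estimate for two copies of a decoder. Attaching a polynomial with a reflection symmetry to a code recalls the quantum MacWilliams identities \cite{SL}.

The paper is organized as follows. Sec.~\ref{SecII} collects notation and known facts. In Sec.~\ref{SecIII} the two consequences of the Schwarz inequality for codes are derived. They are converted into upper bounds in Sec.~\ref{SecIV}, and input states which nearly attain these bounds are constructed in Sec.~\ref{SecV}. Finally, Sec.~\ref{SecVI} extends the upper bounds to Gaussian channels.

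\section{Basic properties of channels and capacities\label{SecII}}
In this section we fix our notation and recall the results needed later. Logarithms are natural unless bits are specified. Outside Sec.~\ref{SecVI} all Hilbert spaces have finite dimension.

A channel $\map N:\set B(A)\to\set B(B)$ has an isometric dilation $V:A\to B\otimes E$. Its adjoint is $\map N^\dagger(Y)=V^\dagger YV$, where $Y$ stands for $Y\otimes I_E$, and its complement is $\map N^c(\rho)=\Tr_B V\rho V^\dagger$. With $\Pi=VV^\dagger$ the Schwarz inequality reads
\begin{equation}
\map N^\dagger(Y^\dagger Y)-\map N^\dagger(Y)^\dagger\map N^\dagger(Y)=V^\dagger Y^\dagger(I-\Pi)YV\geq0.
\label{schwarz}
\end{equation}

A code of size $K$ for a channel $\map M$ consists of input vectors $\psi_1,\ldots,\psi_K$ with $\sum_a\|\psi_a\|^2=K$ and of a decoding channel $\map R$ with output $\mathbb C^K$. The operators $Y_{ab}=\map R^\dagger(|a\>\<b|)$ fulfill
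\begin{equation}
Y_{ab}^\dagger=Y_{ba},\qquad Y_{ab}^\dagger Y_{ab}\leq Y_{bb},\qquad \sum_bY_{bb}=I.
\label{decoder}
\end{equation}
The input $K^{-1/2}\sum_a|a\>\otimes\psi_a$ yields a maximally entangled state with fidelity
\begin{equation}
F=K^{-2}\sum_{a,b}\<\psi_a,\map M^\dagger(Y_{ab})\psi_b\>.
\end{equation}
The capacity $Q(\map N)$ is the supremum of the rates $R$ for which $\map N^{\otimes n}$ has codes with $K\geq e^{nR}$ and $F\to1$. A symmetric side channel $\map S$ has a dilation with $E=B$ whose range lies in the symmetric subspace of $B\otimes B$. The capacity $\Qs(\map N)$ is defined in the same way with $\map N^{\otimes n}\otimes\map S_n$, where the dimension of $\map S_n$ is unrestricted. The following facts are known \cite{SSW,SY}.

\begin{theorem}\label{known}
For every channel $\map N$ the following statements hold:
\begin{itemize}
\item[(1)] $\Qs(\map N)=\frac12\sup\,[I(U;BC)-I(U;EC)]$. Here $I$ is the quantum mutual information after the action of $V$, and the supremum runs over all states on $U\otimes A\otimes C$ and all systems $U,C$.
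\item[(2)] $Q(\map N)\leq\Qs(\map N)$ and $Q(\map N)\leq P(\map N)\leq2\Qs(\map N)$.
\end{itemize}
\end{theorem}

We consider two qubit channels. The BB84 channel $\map B_p$ applies a bit flip and a phase flip independently, each with probability $p<1/2$. Its private capacity bounds the key rate of the BB84 protocol with one-way postprocessing and error rate $p$ \cite{SS}. The depolarizing channel $\map D_p$ applies each of the Pauli matrices $\sigma_x,\sigma_y,\sigma_z$ with probability $p/3$. We put
\begin{equation}
\lambda=1-2p,\quad\delta=2\lambda^2-1\quad\text{for }\map B_p,\qquad\qquad
\lambda=1-4p/3,\quad\delta=1-4p\quad\text{for }\map D_p.
\end{equation}
In both cases the no-cloning point is $\delta=0$. For $\map B_p$ this means $p\approx0.1464$.

\section{Schwarz forms and quantum codes\label{SecIII}}
In this section we attach a number to every code and every bilinear map $m:\set B(B)\times\set B(B)\to\set B(A)$. For a good code this number is close to one on a certain set of maps, and it is small on the same set with the arguments exchanged.

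We call $m$ a \emph{Schwarz form} of a channel if, for some dilation $V$ and some operator $W$ on $B\otimes E$,
\begin{equation}
m(X,Y)=V^\dagger XWYV,\qquad\|W\|\leq1,\qquad WV=V.
\label{form}
\end{equation}
The choices $W=I$ and $W=\Pi$ give the two terms on the left of Eq.~(\ref{schwarz}). The \emph{opposite} of $m$ is $m^\op(X,Y)=m(Y,X)$.

A tensor product of Schwarz forms is a Schwarz form of the product channel, and $(m_1\otimes m_2)^\op=m_1^\op\otimes m_2^\op$. For a symmetric side channel we may take $W$ to be the swap. This gives the Schwarz form
\begin{equation}
m_{\map S}(X,Y)=V^\dagger(X\otimes Y)V=m_{\map S}^\op(X,Y).
\label{side}
\end{equation}

\begin{theorem}\label{code}
For a code of size $K$ and fidelity $F$ define
\begin{equation}
\Phi(m)=K^{-3}\sum_{a,b,c}\<\psi_a,m(Y_{ab},Y_{bc})\psi_c\>.
\label{Phi}
\end{equation}
Then the following statements hold:
\begin{itemize}
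\item[(1)] If $m$ is a Schwarz form, then $2F^2-1\leq|\Phi(m)|\leq1$.
\item[(2)] If $m^\op$ is a Schwarz form, then $|\Phi(m)|\leq1/K$.
\end{itemize}
\end{theorem}
\Proof
For {\it (1)} we introduce two vectors in the direct sum of $K$ copies of $B\otimes E$, with components
\begin{equation}
\Psi_b=K^{-3/2}\sum_cY_{bc}V\psi_c,\qquad\Psi^0_b=K^{-1/2}V\psi_b.
\end{equation}
We have $\|\Psi^0\|=1$, $\<\Psi^0,\Psi\>=F$ and $\Phi(m)=\<\Psi,W\Psi\>$. Furthermore $\|\Psi\|\leq1$, because $\|Y_{bc}\|\leq1$ and $\sum_c\|\psi_c\|\leq K$.

Now we use a standard saturation argument (cf.\ Ref.~\cite{NAJ}). The contraction $W$ fixes $\Psi^0$, so that
\[
\|W^\dagger\Psi^0-\Psi^0\|^2\leq2-2\,{\rm Re}\<\Psi^0,W\Psi^0\>=0.
\]
Hence $W^\dagger$ fixes $\Psi^0$ as well. Writing $\Psi=F\Psi^0+\Psi^\perp$ we obtain $|\Phi(m)-F^2|=|\<\Psi^\perp,W\Psi^\perp\>|\leq1-F^2$, which proves {\it (1)}.

In case {\it (2)} we have $\Phi(m)=K^{-3}\sum_{a,b,c}\<Y_{cb}V\psi_a,WY_{ab}V\psi_c\>$. The Cauchy--Schwarz inequality and Eq.~(\ref{decoder}) give
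\[
|\Phi(m)|\leq K^{-3}\sum_{a,b,c}\|Y_{ab}V\psi_c\|^2\leq K^{-3}\sum_{a,b,c}\<V\psi_c,Y_{bb}V\psi_c\>,
\]
and the last expression equals $1/K$.\Done

If both $m$ and $m^\op$ are Schwarz forms of $\map N$, this theorem applied to $m^{\otimes n}\otimes m_{\map S}$ yields $\Qs(\map N)=0$. This is a no-cloning criterion of the kind found in Ref.~\cite{ZW}. In the next section it is shown that the theorem still restricts the rate when the two sets of forms are disjoint.

\section{Construction of upper bounds\label{SecIV}}
In this section the Schwarz forms of a channel are joined to their opposites by a complex curve. We first derive a bound which holds for any such curve, and then construct curves for our two channels. We write $\zeta=s+i\theta$ and use standard properties of subharmonic functions \cite{Ransford}.

\begin{lemma}\label{slope}
Let $\alpha>0$ and let $\Phi_n$ be holomorphic functions on a fixed disc around $\zeta=\alpha$, with $|\Phi_n(\alpha)|\geq1/2$ for large $n$. Let $G$ be a smooth real function on this disc which vanishes for $s=\alpha$. Suppose that $|\Phi_n|\leq1$ for $s\geq\alpha$ and that
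\begin{equation}
\ln|\Phi_n(\zeta)|\leq n\Big[G(\zeta)-R\,\frac{\alpha-s}{2\alpha}\Big]\qquad\text{for }s\leq\alpha.
\label{majorant}
\end{equation}
Then $R\leq-2\alpha\,\partial_sG(\alpha)$.
\end{lemma}
\Proof
Let $U$ be the bracket in Eq.~(\ref{majorant}). The mean of $\ln|\Phi_n|$ over a circle of radius $\varepsilon$ around $\alpha$ is at least $-\ln2$. Dividing by $n$ and letting $n\to\infty$ we find
\[
0\leq\int_{\pi/2}^{3\pi/2}U(\alpha+\varepsilon e^{i\varphi})\,d\varphi=-2\varepsilon\,\partial_sU(\alpha)+o(\varepsilon).
\]
Thus $\partial_sU(\alpha)\leq0$, which is the assertion.\Done

\begin{theorem}\label{discs}
Let $m_z$ be a bilinear map which depends rationally on $z$, and let $\alpha>0$. Suppose that
\begin{itemize}
\item[(1)] $m_z$ is a Schwarz form of $\map N$ for $|z|\geq e^\alpha$,
\item[(2)] $m_z^\op$ is a Schwarz form of $\map N$ for $|z|\leq e^{-\alpha}$,
\item[(3)] all poles of $m_z$ lie in the interval $(-e^\alpha,-e^{-\alpha})$, and their total order is $d$.
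\end{itemize}
Then
\begin{equation}
\Qs(\map N)\leq\frac{4\pi d\,q}{(1-q^2)^2},\qquad q=e^{-\pi^2/(2\alpha)}.
\label{main}
\end{equation}
\end{theorem}
\Proof
Consider assisted codes with $K\geq e^{nR}$ and $F\to1$, and put $\Phi_n(\zeta)=\Phi(m_z^{\otimes n}\otimes m_{\map S_n})$ with $z=e^\zeta$. By Eq.~(\ref{side}) and Theorem~\ref{code}, for large $n$ we have $1/2\leq|\Phi_n|\leq1$ if $s\geq\alpha$, and $|\Phi_n|\leq e^{-nR}$ if $s=-\alpha$.

The Green function of the strip $|s|<\alpha$ with pole $\zeta_0=s_0+i\theta_0$ is
\begin{equation}
G_{\zeta_0}(\zeta)=\frac12\ln\frac{\cosh\frac{\pi(\theta-\theta_0)}{2\alpha}+\cos\frac{\pi(s+s_0)}{2\alpha}}{\cosh\frac{\pi(\theta-\theta_0)}{2\alpha}-\cos\frac{\pi(s-s_0)}{2\alpha}}.
\end{equation}
Let $G$ be the sum of $G_{\zeta_0}$ over all $\zeta_0$ for which $e^{\zeta_0}$ is a pole of $m_z$, counted with order. The sum converges exponentially and has period $2\pi i$. Each odd multiple of $\pi$ occurs $d$ times as a value of $\theta_0$.

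The pole orders of $\Phi_n$ are at most $n$ times those of $m_z$. Therefore $\ln|\Phi_n|-nG+nR(\alpha-s)/(2\alpha)$ is bounded above near the poles and extends to a subharmonic function on the annulus $e^{-\alpha}<|z|<e^\alpha$. It is non-positive on both boundary circles. So the maximum principle gives Eq.~(\ref{majorant}).

With $\varphi=\pi s_0/(2\alpha)$ and $t=\pi|\theta_0|/(2\alpha)$ we compute
\[
-2\alpha\,\partial_sG_{\zeta_0}(\alpha)=\frac{\pi\cos\varphi}{\cosh t-\sin\varphi}\leq\frac\pi{\sinh t},
\]
where $\cos\varphi\sinh t+\sin\varphi\leq\cosh t$ has been used. Lemma~\ref{slope} yields
$R\leq4\pi d\sum_{j\geq0}q^{2j+1}/(1-q^{4j+2})$, and this implies Eq.~(\ref{main}).\Done

For both of our channels there is a curve with $d=2$ whose parameter $\alpha$ is of order $\sqrt\delta$.

\begin{theorem}\label{upper}
The bound $\Qs\leq8\pi q/(1-q^2)^2$ with $q=e^{-\pi^2/(2\alpha)}$ holds in the following cases:
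\begin{itemize}
\item[(1)] for $\map B_p$ with $0<\delta<1$, where $\tanh(\alpha/2)=\sqrt\delta$;
\item[(2)] for $\map D_p$ with $1/6\leq p<1/4$, where
\begin{equation}
\cosh^2\alpha=\frac{3(2+\gamma)^2}{2(6-\gamma)},\qquad\gamma=\frac{(1-4p)(9-8p)}{12p(1-p)}.
\label{alpha}
\end{equation}
\end{itemize}
\end{theorem}
\Proof
For {\it (1)} let $e_1,e_2$ be independent random signs with mean $\lambda$, and let $E$ be their $L^2$ space. Let $U$ be the unitary operator on $B\otimes E$ which applies $\sigma_z$ if $e_1=-1$ and $\sigma_x$ if $e_2=-1$. Then $V\psi=U(\psi\otimes1)$ dilates $\map B_p$. The matrices $\sigma_{ab}=\sigma_x^a\sigma_z^b$ with $a,b\in\{0,1\}$ fulfill $U^\dagger\sigma_{ab}U=\sigma_{ab}\otimes e_1^ae_2^b$.

On functions of one sign $e$ define $T_x1=1$ and $T_x(e-\lambda)=x(e-\lambda)$. Since $1$ and $e-\lambda$ are orthogonal, $T_x$ is a contraction for complex $|x|\leq1$. Let $\Sigma$ exchange $e_1$ and $e_2$, and put $W=U[I\otimes\Sigma(T_x\otimes T_x)]U^\dagger$. The resulting Schwarz form is
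\begin{equation}
m^{(\kappa)}(\sigma_{ab},\sigma_{a'b'})=\varphi_{a+b'}\,\varphi_{b+a'}\,\sigma_{ab}\sigma_{a'b'},\qquad
(\varphi_0,\varphi_1,\varphi_2)=(1,\lambda,\kappa),
\end{equation}
with $\kappa=\lambda^2+(1-\lambda^2)x$. Thus $m^{(\kappa)}$ is quadratic in $\kappa$, and it is a Schwarz form on the disc with diameter $[\delta,1]$. Exchanging the two matrices produces the sign $(-1)^{ab'+ba'}$, so that the opposite of $m^{(\kappa)}$ is $m^{(-\kappa)}$. The map $\kappa=\sqrt\delta\,(z-1)/(z+1)$ takes $|z|\geq e^\alpha$ to this disc and $|z|\leq e^{-\alpha}$ to its negative. Theorem~\ref{discs} applies with a double pole at $z=-1$.

For {\it (2)} we consider the bilinear maps with $m(I,I)=I$, $m(\sigma_j,I)=m(I,\sigma_j)=\lambda\sigma_j$ and
\begin{equation}
m(\sigma_j,\sigma_j)=\mu I,\qquad m(\sigma_j,\sigma_k)=\kappa\,\sigma_j\sigma_k\quad(j\neq k),
\end{equation}
where $j,k\in\{x,y,z\}$. Taking the opposite again replaces $\kappa$ by $-\kappa$. The block matrix $\Lambda=\frac13[\sigma_j\sigma_k]$ is an orthogonal projection on $\mathbb C^3\otimes A$, and
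\[
[m(\sigma_j,\sigma_k)]=(\mu+2\kappa)\Lambda+(\mu-\kappa)(I-\Lambda).
\]
Define $T:\mathbb C^3\otimes A\to B\otimes E$ by $T(|j\>\otimes\psi)=(I-\Pi)\sigma_jV\psi$. Then
\[
T^\dagger T=[\map D_p^\dagger(\sigma_j\sigma_k)-\lambda^2\sigma_j\sigma_k]=v\Lambda+u(I-\Lambda),
\]
with $u=1-\lambda$ and $v=(1+3\lambda)u=4(1-p)u$. Hence $\Pi$, $\Pi_1=T\Lambda T^\dagger/v$ and $\Pi_2=T(I-\Lambda)T^\dagger/u$ are mutually orthogonal projections. The choice $W=\Pi+x\Pi_1+y\Pi_2$ shows that $m$ is a Schwarz form whenever
\begin{equation}
\mu+2\kappa=3\lambda^2+vx,\qquad\mu-\kappa=uy,\qquad|x|\leq1,\quad|y|\leq1.
\label{bidisc}
\end{equation}

The number $\gamma$ of Eq.~(\ref{alpha}) equals $4(3\lambda^2-u-v)/(3v)$, and $0<\gamma\leq23/15$ in the stated range. We choose the curve
\begin{equation}
\mu+2\kappa=3\lambda^2+v(w-1),\qquad\mu-2\kappa=3\lambda^2+v(\tilde w-1),\qquad\tilde w=-\frac{6(w+\gamma)}{6+w}.
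\end{equation}
It has simple poles at $w=\infty$ and $w=-6$. The map $w\mapsto\tilde w$ is an involution and takes $m$ to $m^\op$.

Let us verify Eq.~(\ref{bidisc}) on the disc $|w-1|\leq1$. Clearly $x=w-1$, and $y=1$ at $w=0$. With $a=2-\gamma/2\in(1,2)$ we obtain for $w\neq0$
\begin{equation}
\frac{1-p}{1-y}=\frac{6+w}{w(6a-w)}=\frac1{aw}+\frac{1+a}{a(6a-w)}.
\end{equation}
On the disc we have ${\rm Re}\,w^{-1}\geq1/2$ and ${\rm Re}\,(6a-w)^{-1}\geq1/(6a)$. So the real part of this expression is at least
\[
\frac{4a+1}{6a^2}\geq\frac3{4a}\geq\frac{1-p}2,
\]
where the last inequality is equivalent to $12p\leq9-8p$. Consequently ${\rm Re}\,(1-y)^{-1}\geq1/2$, i.e. $|y|\leq1$.

Thus $m$ is a Schwarz form on the disc with diameter $[0,2]$, and $m^\op$ is one on its image, the disc with diameter $[-\frac34(2+\gamma),-\gamma]$. By Eq.~(\ref{alpha}) the quadruples
\[
\big(-\tfrac34(2+\gamma),\,-\gamma,\,0,\,2\big)\qquad\text{and}\qquad\big(-e^{-\alpha},\,e^{-\alpha},\,e^\alpha,\,-e^\alpha\big)
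\]
have the same cross ratio. The real M\"obius map $w\mapsto z$ between them takes the two discs to $|z|\geq e^\alpha$ and $|z|\leq e^{-\alpha}$. Both poles lie on the real arc from $2$ through $\infty$ to $-\frac34(2+\gamma)$, which is mapped to $(-e^\alpha,-e^{-\alpha})$. So Theorem~\ref{discs} applies with $d=2$.\Done

For the depolarizing channel this theorem gives the following values in bits, rounded up:
\begin{center}
\begin{tabular}{l|ccccc}
$p$&$0.21$&$0.22$&$0.23$&$0.24$&$0.245$\\ \hline
no-cloning bound $1-4p$&$0.16$&$0.12$&$0.08$&$0.04$&$0.02$\\
Theorem~\ref{upper}&$\;0.094\;$&$\;0.032\;$&$\;5.5\cdot10^{-3}\;$&$\;1.1\cdot10^{-4}\;$&$\;4.8\cdot10^{-7}$
\end{tabular}
\end{center}
The private capacity is at most twice the entry in the last row. Likewise, the one-way BB84 key rate at an error rate of $14\%$ is below $2.3\cdot10^{-4}$ bits, compared with $0.029$ bits from Ref.~\cite{SS}.

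No refinement of the method of degradable extensions can reproduce this behavior. Recall that a channel is degradable if its complement can be obtained from it by processing the output.

\begin{corollary}\label{extension}
Let $\map D_p=\map R\circ\map T$ with $p<1/4$, a channel $\map R$ and a degradable channel $\map T$. Then $Q(\map T)\geq(1-4p)^2/8$. In particular, for all $p$ sufficiently close to $1/4$ the infimum of $Q(\map T)$ is strictly larger than each of $Q(\map D_p)$, $P(\map D_p)$ and $\Qs(\map D_p)$.
\end{corollary}
\Proof
Send half of a Bell state on $U\otimes A$ through $\map T$. A dilation of the degrading map splits the output into $E'C$, where $UE'$ has the same state as $UE$. The conditional mutual information $I(U;C|E')$ is twice the coherent information, so it is at most $2Q(\map T)$. By the theorem of Fawzi and Renner \cite{FR} some channel on $E'$ recovers the state of $UE'C$ with root fidelity at least $e^{-I(U;C|E')/2}$. The trace distance is then at most $\sqrt{2Q(\map T)}$.

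We apply this channel to $E$ and process both copies of the output with $\map R$. This yields two qubits whose Bell fidelities with $U$ are $1-p$ and at least $1-p-\sqrt{2Q(\map T)}$. The sum of the two Bell projections has norm $3/2$, which gives the inequality. The last statement follows from Theorems~\ref{known} and \ref{upper}.\Done

\section{Construction of nearly optimal input states\label{SecV}}
In this section it is shown that the essential singularity of our bounds is a property of $\Qs$ itself. We first express the information difference of Theorem~\ref{known} as an integral over a parameter $\tau>0$. The receiver has an advantage only in a narrow window of values of $\tau$. Then we concentrate the integral on this window by interference in the auxiliary system $C$.

Fix strictly positive states $\sigma,\rho$ and an operator $\xi$ on $A$ with $\xi\rho^{-1}\xi^\dagger\leq\sigma$. For a channel $\map M$ let $\sigma',\rho',\xi'$ be their images, restricted to the support of $\map M(I)$. Complete positivity gives the Schwarz inequality $\xi'\rho'^{-1}\xi'^\dagger\leq\sigma'$. With the spectral decompositions $\sigma'=\sum_ia_i|a_i\>\<a_i|$ and $\rho'=\sum_jb_j|b_j\>\<b_j|$ we define
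\begin{equation}
g_{\map M}(\tau)=\sum_{i,j}\frac{|\<a_i|\xi'|b_j\>|^2}{a_i+\tau b_j}.
\end{equation}
These quadratic forms are the usual building blocks of monotone metrics \cite{LR}. Their realization with a reference system also plays a role in Ref.~\cite{Hirche}.

\begin{theorem}\label{input}
Let $r(\tau)=\sum_{j=1}^Nc_j/(h_j+\tau)$ with real $c_j$ and $h_j>0$. Put $M=\sum_j|c_j|/h_j>0$ and $Z=2+\sum_jh_j$. Then for $0<\varepsilon\leq1/2$
\begin{equation}
\Qs(\map N)\geq\frac{\varepsilon^2}{4M^2Z}\int_0^\infty\frac{r(\tau)^2}{1+\tau}\Big[g_{\map N}(\tau)-\frac{g_{\map N^c}(\tau)}{(1-\varepsilon)^2}\Big]d\tau.
\label{lower}
\end{equation}
\end{theorem}
\Proof
Let $H={\rm diag}(h_j)$ and $\beta_j=\sqrt{\varepsilon|c_j|/M}$. Let $v\in\mathbb R^{N+1}$ have the components $v_j={\rm sgn}(c_j)\beta_j/\sqrt2$ and $v_{N+1}=0$. For $u\in\{0,\pm1\}$ we put
\begin{equation}
H_u=\begin{pmatrix}H&u\beta\\u\beta^T&1\end{pmatrix},\qquad
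f_u(\tau)=v^T(H_u+\tau)^{-1}v,\qquad
\omega_u=\begin{pmatrix}\sigma&\xi\otimes v^T\\\xi^\dagger\otimes v&\rho\otimes H_u\end{pmatrix}.
\end{equation}
Since $\beta^TH^{-1}\beta=\varepsilon$, the matrices $H_u$ are strictly positive. Block inversion gives
\begin{equation}
f_{\pm1}(\tau)-f_0(\tau)=\frac{\varepsilon^2\,r(\tau)^2}{2M^2\,[1+\tau-\beta^T(H+\tau)^{-1}\beta]}.
\label{gap}
\end{equation}
The bracket lies between $(1-\varepsilon)(1+\tau)$ and $1+\tau$. As $f_0\leq\varepsilon/2$ and $|r|\leq M$, we have $f_u\leq\varepsilon$ for $\tau\geq0$. Thus the Schur complement $\sigma-f_u(0)\xi\rho^{-1}\xi^\dagger$ is positive, and $\omega_u/Z$ is a state on $A\otimes C$ with $C=\mathbb C^{N+2}$.

Let $U$ be a uniform classical bit which selects $\omega_1/Z$ or $\omega_{-1}/Z$. These two states differ by a unitary operator on $C$, and their mean is $\omega_0/Z$. With $S(\omega)=-\Tr\omega\ln\omega$, Theorem~\ref{known} gives
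\begin{equation}
2Z\,\Qs(\map N)\geq\chi(\map N)-\chi(\map N^c),\qquad\chi(\map M)=S(\omega_0')-S(\omega_1'),
\label{holevo}
\end{equation}
where $\omega_u'=(\map M\otimes{\rm id})(\omega_u)$. Positive matrices of equal size and trace fulfill
\[
S(\omega_0')-S(\omega_1')=\int_0^\infty[\ln\det(t+\omega_0')-\ln\det(t+\omega_1')]\,dt.
\]
In our case the determinants factorize as
\[
\det(t+\omega_u')=\det(t+\rho'\otimes H_u)\,\det(t+\sigma'-X_u),\qquad X_u=\xi'\rho'^{-1}f_u(t\rho'^{-1})\,\xi'^\dagger.
\]
The first factor contributes $S(H_0)-S(H_1)$ for every channel, so it cancels in Eq.~(\ref{holevo}). The second factor contributes the integrand
\[
\int_0^1\Tr\big[(t+\sigma'-(1-y)X_0-yX_1)^{-1}(X_1-X_0)\big]\,dy.
\]
Because $0\leq X_0\leq X_1\leq\varepsilon\sigma'$, this lies between $\Delta(t)=\Tr[(t+\sigma')^{-1}(X_1-X_0)]$ and $\Delta(t)/(1-\varepsilon)$. Substituting $t=\tau b_j$ in each term we find
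\[
\int_0^\infty\Delta(t)\,dt=\int_0^\infty[f_1(\tau)-f_0(\tau)]\,g_{\map M}(\tau)\,d\tau.
\]
We insert Eq.~(\ref{gap}) and use the lower estimates for $\map N$ and the upper estimates for $\map N^c$. This proves Eq.~(\ref{lower}).\Done

Concentrating $r$ on a narrow window makes $M$ large. The next theorem quantifies this cost.

\begin{theorem}\label{window}
Let $\map N_\delta$ be channels with $g_{\map N_\delta}(\tau)=g_\delta/(1+\tau)$, where $g_\delta\to g_0>0$ as $\delta\downarrow0$. Suppose that the ratio $\vartheta_\delta(s)=g_{\map N_\delta^c}(e^s)/g_{\map N_\delta}(e^s)$ is uniformly bounded for real $s$ and small $\delta$, and that
\begin{equation}
\vartheta_\delta(s)=1-a\delta+bs^2+o(\delta+s^2)\qquad\text{as }(\delta,s)\to0
\label{expansion}
\end{equation}
with $a,b>0$. Then $\liminf_{\delta\downarrow0}\sqrt\delta\,\ln\Qs(\map N_\delta)\geq-\pi^2\sqrt{b/a}$.
\end{theorem}
\Proof
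The entire function
\[
f(x)=\frac\pi4\int_{-1}^1\cos(\pi t/2)\,e^{itx}\,dt=\frac{\cos x}{1-4x^2/\pi^2}
\]
fulfills $|f(x)|\leq e^{|{\rm Im}\,x|}$, and Plancherel's theorem gives $\int x^2f^2\,dx=\frac{\pi^2}4\int f^2\,dx$. Fix $k_0>\frac\pi2\sqrt{b/a}$ and put $k=k_0/\sqrt\delta$, $\varepsilon=\delta^2$ and $\phi(s)=e^{-s^2}f(ks)$. The integral in Eq.~(\ref{lower}) equals
\begin{equation}
g_\delta\int_{-\infty}^\infty r(e^s)^2\,\Big[1-\frac{\vartheta_\delta(s)}{(1-\varepsilon)^2}\Big]\frac{ds}{4\cosh^2(s/2)}.
\label{integral}
\end{equation}
Let us first insert $\phi(s)$ in place of $r(e^s)$ and substitute $s=x/k$. The bracket multiplied by $k^2$ tends to $ak_0^2-bx^2$, and it is bounded by a constant times $1+x^2$. By dominated convergence the expression (\ref{integral}) is
\begin{equation}
\frac{g_0+o(1)}{4k^3}\Big(ak_0^2-\frac{\pi^2b}4\Big)\int f^2\,dx,
\label{value}
\end{equation}
which is positive for small $\delta$. The same holds for every $r$ with $\sup_{\tau>0}|r(\tau)-\phi(\ln\tau)|=o(k^{-3})$.

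It remains to construct such a rational function. Cauchy's formula on the plane slit along the negative axis gives
\[
\phi(\ln\tau)=\int_0^\infty\frac{w(h)\,dh}{h+\tau},\qquad w(h)=-\frac1\pi\,{\rm Im}\,\phi(\ln h+i\pi),\qquad|w(h)|\leq e^{\pi^2+\pi k-(\ln h)^2}.
\]
We restrict the integral to $[1/L,L]$ with $L=\exp(k^{2/3})$. This causes a uniform error $O(e^{\pi k-k^{4/3}})$. Let $J=\lceil k^2L^2\rceil$. By Carath\'eodory's theorem the positive and the negative part of $w(h)\,dh$ can each be replaced by a measure with at most $J$ atoms in $[1/L,L]$ and with the same moments of orders $0,\ldots,J-1$. Let $h_j$ and $c_j$ be the positions and signed masses of these atoms. Then $\sum_j|c_j|=O(e^{\pi k})$. In the expansion
\[
\frac1{h+\tau}=\sum_{l<J}\frac{(L-h)^l}{(L+\tau)^{l+1}}+\frac1{h+\tau}\Big(\frac{L-h}{L+\tau}\Big)^J
\]
the last term is at most $Le^{-k^2}$. So the replacement causes a uniform error $O(Le^{\pi k-k^2})$.

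The resulting function $r$ has $M\leq e^{\pi k+o(k)}$ and $Z\leq2+2JL=e^{o(k)}$. Equations~(\ref{lower}) and (\ref{value}) yield $\Qs(\map N_\delta)\geq e^{-2\pi k-o(k)}$. Finally we let $k_0$ decrease to $\frac\pi2\sqrt{b/a}$.\Done

Combining this construction with the bounds of Sec.~\ref{SecIV} we arrive at the asymptotic law for the assisted capacity.

\begin{theorem}\label{law}
As $\delta\downarrow0$ the following statements hold:
\begin{itemize}
\item[(1)] For the BB84 channel $-\sqrt\delta\,\ln\Qs(\map B_p)$ converges to $\pi^2/4$.
\item[(2)] For the depolarizing channel the lower and upper limits of $-\sqrt\delta\,\ln\Qs(\map D_p)$ lie between
\begin{equation}
\pi^2\sqrt{27/392}=2.590\ldots\qquad\text{and}\qquad\pi^2\sqrt{31/448}=2.596\ldots.
\end{equation}
\end{itemize}
\end{theorem}
\Proof
In Theorem~\ref{upper} we have $\alpha\sim2\sqrt\delta$ for $\map B_p$. For $\map D_p$ we have $\gamma\sim28\delta/9$ and $\alpha^2\sim7\gamma/6\sim98\delta/27$. This gives the required upper bounds on $\Qs$. For the lower bounds we verify the assumptions of Theorem~\ref{window}.

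For {\it (1)} take $\sigma=\rho=I/2$ and $\xi=\sigma_z/2$, so that $g_\delta=\lambda^2$. The environment consists of two qubits which record the two flips. With $\varrho={\rm diag}(1-p,p)$ it receives $\sigma'=\rho'=\varrho\otimes\varrho$ and $\xi'=\sqrt{p(1-p)}\,\varrho\otimes\sigma_x$. Hence
\begin{equation}
\vartheta_\delta(s)=\frac{1-\lambda^2}{\lambda^2\,[1-\lambda^2\tanh^2(s/2)]}.
\end{equation}
This ratio is bounded and fulfills Eq.~(\ref{expansion}) with $a=2$ and $b=1/8$.

For {\it (2)} take $\sigma={\rm diag}(\frac34,\frac14)$, $\rho={\rm diag}(\frac14,\frac34)$ and $\xi=\frac12|0\>\<1|$, so that $g_\delta=\lambda^2/(2+\lambda)$. A dilation with $E=\mathbb C^4$ is
\[
V|0\>=|0\>|e_+\>+\sqrt{2p/3}\,|1\>|3\>,\qquad V|1\>=|1\>|e_-\>+\sqrt{2p/3}\,|0\>|2\>,
\]
where $|e_\pm\>=\sqrt{1-p}\,|0\>\pm\sqrt{p/3}\,|1\>$. With $\Sigma_\pm=\frac34|e_\pm\>\<e_\pm|+\frac14|e_\mp\>\<e_\mp|$ the environment receives
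\[
\sigma'=\Sigma_++\tfrac p6|2\>\<2|+\tfrac p2|3\>\<3|,\qquad
\rho'=\Sigma_-+\tfrac p2|2\>\<2|+\tfrac p6|3\>\<3|,\qquad
\xi'=\sqrt{p/6}\,\big(|e_+\>\<2|+|3\>\<e_-|\big).
\]
Therefore $g_{\map D_p^c}(\tau)=\frac p6[\ell(\tau)+\ell(1/\tau)/\tau]$ with
\begin{equation}
\ell(\tau)=\<e_\pm|(\Sigma_\pm+p\tau/2)^{-1}|e_\pm\>=\frac{(6-4p)\tau+4(1-p)}{3p\tau^2+(6-4p)\tau+3(1-p)}.
\end{equation}
Thus $\vartheta_\delta(s)$ is bounded, jointly smooth and even in $s$. Putting $\tau=1$ and $p=1/4$, respectively, we find
\begin{equation}
\vartheta_\delta(0)=\frac{(1-\delta)(4+\delta)}{(2+\delta)^2},\qquad
\vartheta_0(\ln\tau)=1+\frac{(\tau-1)^2(27\tau^2+70\tau+27)}{(3\tau^2+20\tau+9)(9\tau^2+20\tau+3)}.
\end{equation}
So Eq.~(\ref{expansion}) holds with $a=7/4$ and $b=31/256$.\Done

\section{Generalization to bosonic Gaussian channels\label{SecVI}}
So far the growth of $\Phi_n$ between the two discs has been controlled by the degree of a rational function. In this section we show that a local bound can take its place, so that channels of infinite dimension can be treated as well. Theorem~\ref{code} and its proof hold for such channels without change.

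Let $D(\xi)$, $\xi\in\mathbb R^2$, be the Weyl operators of one mode. They obey $D(\xi)D(\xi')=e^{-i\xi\wedge\xi'/2}D(\xi+\xi')$, where $\wedge$ is the standard symplectic form. The Gaussian channel with gain $\eta$ and added noise $N\geq|1-\eta|/2$ is defined by
\begin{equation}
\map G_{\eta,N}^\dagger(D(\xi))=e^{-N|\xi|^2/2}D(\sqrt\eta\,\xi).
\end{equation}
This family comprises the thermal attenuators, the thermal amplifiers and the additive noise channels. For $\eta>1/2$ the no-cloning point is $N=\eta/2$. We impose no energy constraint on the codes.

\begin{theorem}\label{gauss}
Fix $\eta>1/2$ and put $\delta=\eta/2-N$ and $r=N-|1-\eta|/2$. There is a constant $C_\eta$ such that for all sufficiently small $\delta>0$
\begin{equation}
Q(\map G_{\eta,N})\leq\Qs(\map G_{\eta,N})\leq C_\eta\exp\Big(-\pi^2\sqrt{r/(8\delta)}\Big).
\end{equation}
\end{theorem}
\Proof
Note that $r$ has a positive limit as $\delta\downarrow0$. With $\mu=(\eta-1)/2$ we consider
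\begin{equation}
m^{(\kappa)}(D(\xi),D(\xi'))=\chi_\kappa(\xi,\xi')\,D(\sqrt\eta(\xi+\xi')),\qquad
\chi_\kappa=e^{-N(|\xi|^2+|\xi'|^2)/2-\mu\,\xi\cdot\xi'-i\kappa\,\xi\wedge\xi'}.
\label{gform}
\end{equation}
Its opposite is $m^{(-\kappa)}$.

First we show that $m^{(\kappa)}$ is a Schwarz form for $|\kappa-\delta-r|\leq r$. Let $D_F(f)$, $f\in\mathbb C^2$, be the displacement operators of two further modes, with vacuum expectation $e^{-\|f\|^2/2}$. Put $r_\pm=N\pm(1-\eta)/2\geq r$. Identifying $\xi$ with a complex number, let $f_\xi=(\sqrt{r_+/2}\,\xi,\sqrt{r_-/2}\,\bar\xi)$. The operators $D(\sqrt\eta\,\xi)\otimes D_F(f_\xi)$ obey the same relations as the $D(\xi)$. By the Stone--von Neumann theorem they are unitarily equivalent to $D(\xi)\otimes I_E$, so that $V\psi=\psi\otimes|0\>$ dilates the channel.

Let $W=x_+^{n_+}x_-^{n_-}$, where $n_\pm$ are the two photon numbers and $x_\pm=\mp[1-(\kappa-\delta)/r_\pm]$. On the stated disc $|x_\pm|\leq1$. With $x={\rm diag}(x_+,x_-)$ we have
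\[
\<0|D_F(f)WD_F(f')|0\>=e^{-\|f\|^2/2-\|f'\|^2/2-\<f,xf'\>},\qquad
\<f_\xi,xf_{\xi'}\>=\mu\,\xi\cdot\xi'+i(\kappa-\eta/2)\,\xi\wedge\xi'.
\]
So Eq.~(\ref{form}) reproduces Eq.~(\ref{gform}).

Next we bound $m^{(\kappa)}$ for $|\kappa|\leq r/2$. The symplectic form
\[
\xi_1\wedge\xi_2+\xi_1'\wedge\xi_2'-\eta\,(\xi_1+\xi_1')\wedge(\xi_2+\xi_2')
\]
on pairs $(\xi,\xi')$ is non-degenerate because $\eta\neq1/2$. Let $D_a(\xi,\xi')$ be its irreducible Weyl system on an ancilla. Again by the Stone--von Neumann theorem there is a normal representation $\Gamma$ of all bounded two-mode operators with
\[
\Gamma(D(\xi)\otimes D(\xi'))=D(\sqrt\eta(\xi+\xi'))\otimes D_a(\xi,\xi').
\]
For $|\kappa|<r=N-|\mu|$ the Gaussian $\chi_\kappa$ is a Schwartz function which depends holomorphically on $\kappa$. The Weyl transform maps Schwartz functions continuously to trace class operators. Hence $\chi_\kappa=\Tr(\Omega_\kappa D_a)$ with a holomorphic family $\Omega_\kappa$, and $\|\Omega_\kappa\|_1\leq e^c$ for $|\kappa|\leq r/2$, with $c>0$ independent of small $\delta$. Thus $m^{(\kappa)}(X,Y)=\Tr_a[\Omega_\kappa\Gamma(X\otimes Y)]$.

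Together with Eq.~(\ref{side}), the tensor powers of $\Omega_\kappa$ and $\Gamma$ define $(m^{(\kappa)})^{\otimes n}\otimes m_{\map S}$ as a bilinear map of norm at most $e^{cn}$. Where this definition overlaps with that by Schwarz forms or their opposites, the two agree. Indeed, both are separately weak$^*$ continuous, and they agree on products of Weyl operators with operators of the side channel.

Finally, let $\cosh\alpha=1+\delta/r$ and $\kappa=r\sinh\alpha\,\tanh(\zeta/2)$. The half planes $\pm s\geq\alpha$ are mapped into the discs $|\kappa\mp(\delta+r)|\leq r$. For $|s|\leq2\alpha$ and $|\theta|\leq\Theta:=\pi-5\alpha$ we have
\[
|\kappa|\leq r\,\frac{\sinh\alpha\cosh\alpha}{\sin(5\alpha/2)}<\frac r2
\]
if $\delta$ is small. For codes of rate $R$ define $\Phi_n(\zeta)$ as in Theorem~\ref{discs}. It is holomorphic on this rectangle, and Eq.~(\ref{Phi}) gives $|\Phi_n|\leq e^{cn}$ there. The function
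\[
G(\zeta)=(c+R)\,\frac2\pi\sum_\pm\arctan\frac{\cos[\pi s/(2\alpha)]}{\sinh[\pi(\Theta\pm\theta)/(2\alpha)]}
\]
is bounded and harmonic for $|s|<\alpha$, $|\theta|<\Theta$. It vanishes on the sides $s=\pm\alpha$ and is at least $c+R$ on the ends $\theta=\pm\Theta$. So Theorem~\ref{code} and the maximum principle yield Eq.~(\ref{majorant}), and Lemma~\ref{slope} gives
\[
R\leq\frac{4(c+R)}{\sinh[\pi^2/(2\alpha)-5\pi/2]}.
\]
For small $\delta$ this implies $R\leq C_\eta e^{-\pi^2/(2\alpha)}$. The theorem follows from $\alpha^2\leq2\delta/r$.\Done

\section{Summary and Conclusions}
We have studied how capacities vanish at the no-cloning point. The Schwarz inequality forces a certain functional of a good code to be close to one in one operator ordering and exponentially small in the other. Whenever the two orderings are joined by a suitable complex curve, this limits the rate. It follows that the quantum capacities of the depolarizing, BB84 and noisy Gaussian channels vanish to infinite order, as do the private capacities of the two qubit channels. For the depolarizing channel we have shown that such bounds are out of reach of degradable extensions.

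For the capacity with symmetric side channels of the two qubit channels the form $\exp[-\Theta(1/\sqrt\delta)]$ is exact. The constant is $\pi^2/4$ for the BB84 channel. For the depolarizing channel the small gap between $2.590$ and $2.597$ remains open. Theorem~\ref{law} also shows a limit of the method. Any proof that the unassisted capacity of the depolarizing channel is zero at some $p<1/4$ would have to use a property which fails in the presence of symmetric side channels.

\end{document}
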